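\documentclass[11pt]{amsart}
\usepackage{amssymb,geometry,hyperref}
\numberwithin{equation}{section}
\newcommand{\Cc}{\mathbb C}
\newcommand{\Qq}{\mathbb Q}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Oo}{\mathcal O}
\newcommand{\Bir}{\operatorname{Bir}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\lf}{\lfloor}
\newcommand{\rf}{\rfloor}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\begin{document}

\title{Sources of Calabi--Yau degenerations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Up to isogeny, the source of a degeneration of strict Calabi--Yau varieties is a product of elliptic curves, abelian varieties with complex multiplication by one of four cyclotomic fields, and varieties that are bounded in terms of the dimension of the source alone.
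\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

All varieties are defined over $\Cc$.

By Kulikov's classification, the deepest stratum of a degenerate K3 surface is an elliptic curve or a point. For a minimal degeneration of Calabi--Yau varieties of any dimension, the deepest strata of the central fibre are birational to each other by Koll\'ar's theory of $\Pp^1$-links \cite{Kol13}. Their birational class is called the \emph{source}. It carries the limit of the holomorphic volume form, and it is the object that appears at the boundary of the Baily--Borel compactification \cite{BFMT25}. The source has trivial canonical class, and the problem is to decide which such varieties can occur. Yau's finiteness conjecture suggests that they are bounded when the dimension of the general fibre is fixed. It says nothing when that dimension grows.

The same problem arises for log Calabi--Yau pairs, where the dimension of the source is called the coregularity \cite{Mor22}. Several numerical invariants are controlled by the coregularity (see \cite{FFMP22}), but much less is known about the source itself. Sano \cite{San21} proved that the Calabi--Yau boundary of a plt threefold pair is birationally bounded, and asked about Calabi--Yau hypersurfaces of rationally connected varieties in higher dimension. Birkar \cite{Bir23} proved that rationally connected $\epsilon$-lc Calabi--Yau pairs of fixed dimension are bounded in codimension one. These results concern sources of codimension one and zero. Here the codimension is arbitrary.

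We call a projective variety \emph{$K$-trivial} if it has canonical singularities and numerically trivial canonical class. The \emph{factors} of a $K$-trivial variety are the pieces of the Beauville--Bogomolov decomposition of a terminal model. They are simple abelian varieties and irreducible Calabi--Yau or symplectic varieties; we call the latter two kinds \emph{indecomposable}. Two varieties are \emph{isogenous} if they have quasi-\'etale covers that are isomorphic in codimension one. Degenerations are defined in Definition \ref{defn: degeneration}.

\begin{thm}\label{thm: degenerations}
For every $c$ there is a bounded family $\mathcal B_c$ of projective varieties with the following property. Let $S$ be the source of a degeneration of strict Calabi--Yau varieties of any dimension, and assume that $\dim S\le c$. Then every factor of $S$ is
\begin{enumerate}
\item an elliptic curve, or
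\item a simple abelian variety with complex multiplication by $\Qq(\zeta_d)$, where $d\in\{5,7,9,15\}$, or
\item an indecomposable variety isogenous to a member of $\mathcal B_c$.
\end{enumerate}
\end{thm}

The main step is the corresponding result for pairs. It needs no condition on the dimension or on the rational coefficients of the boundary.

\begin{thm}\label{thm: pairs}
Let $(X,B)$ be a log Calabi--Yau pair with $X$ rationally connected. Assume that its source $S$ is not uniruled and that $\dim S\le c$. Then every factor of $S$ is as in Theorem \ref{thm: degenerations}.
\end{thm}

The source is never uniruled when $K_X+B\sim0$. So Theorem \ref{thm: pairs} applies to every anticanonical divisor $B$ on a klt Fano variety $X$ such that $(X,B)$ is lc.

\begin{cor}\label{cor: consequences}
Consider all the sources in Theorems \ref{thm: degenerations} and \ref{thm: pairs}.
\begin{enumerate}
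\item Their simple abelian factors of dimension at least two fall into finitely many isogeny classes, independently of $c$, and have dimension at most four.
\item The sources of dimension $c$ that have a terminal model with simply connected smooth locus are birationally bounded.
\end{enumerate}
In particular, neither a very general abelian surface nor a very general K3 surface of large degree is such a source.
\end{cor}

In general our results hold only up to isogeny. We do not bound the degree of the Beauville--Bogomolov cover of $S$, and we do not treat uniruled sources.

\medskip
\noindent\textit{Sketch of the proof.} Up to a finite cover, write $S=P\times\Sigma$, where $\Sigma$ collects the factors that are not on our list. Birkar's boundedness theorem and the Reid--Tai criterion, used as in \cite{KL09}, show that no finite quotient of $\Sigma$ is uniruled.

For Theorem \ref{thm: pairs}, a theorem of Koll\'ar and Xu \cite{KX16} lets us assume that $\lf B\rf$ supports a divisor that is nef and big over some base $Z$. Suppose for simplicity that $Z$ is a point. Among the finitely many minimal strata, choose one, $S$, in which the copies of $\Sigma$ have the smallest degree. Let $\gamma$ be a complete intersection curve in such a copy, and let $W\supset S$ be a stratum of one more dimension. Suppose that the normal bundle of $S$ in $W$ is positive on $\gamma$. If $W$ is a $\Pp^1$-link, the degree is smaller at its other end. If not, we produce a fibration over a curve with nef and big relative anticanonical class. Both are impossible. So no boundary component is positive on $\gamma$, and this contradicts the positivity of the boundary.

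For Theorem \ref{thm: degenerations}, we use Theorem \ref{thm: pairs} to extend a power of the volume form of $\Sigma$ to every component of the central fibre. Simple connectedness lets us glue roots of these tensors. This gives a class in $H^{\dim\Sigma}(\Oo)$, which cannot exist.

\medskip
The list of fields in Theorem \ref{thm: pairs} cannot be shortened.

\begin{ex}
Let a finite group $G$ act faithfully on a smooth $K$-trivial variety $S$, with $S/G$ rationally connected. Let $V$ be the toric variety given by the Weyl chambers of type $B$ in $\mathbb Z^G$. Then $G$ permutes the torus fixed points of $V$ freely. The crepant quotient of $(S\times V,S\times\partial V)$ by $G$ is a rationally connected log Calabi--Yau pair with source $S$.

Now let $S$ be an abelian variety with an action of $\mathbb Z[\zeta_d]$ of CM type
$$
\{1,2\},\quad\{1,2,3\},\quad\{1,2,4\},\quad\{1,2,4,7\}\qquad\text{for } d=5,7,9,15
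$$
respectively. These types are primitive, so $S$ is simple. The element $\zeta_d$ has age less than one, so $S/\mu_d$ is uniruled. It is then rationally connected by Lemma \ref{lem: non-uniruled base}.
\end{ex}

\section{Preliminaries}

Our terminology follows \cite{Kol13,BCHM10}. A point is regarded as not uniruled.

\subsection{Sources}

A \emph{log Calabi--Yau pair} is a projective lc pair $(X,B)$ with $B$ an effective $\Qq$-divisor and $K_X+B\sim_\Qq0$. If it is dlt, its \emph{strata} are $X$ and its lc centers. Adjunction makes each stratum $W$ a dlt log Calabi--Yau pair $(W,B_W)$. The minimal strata are the \emph{sources}. The source of an lc pair is that of a dlt model, and its birational class is a crepant birational invariant. If a source $S$ is not uniruled, then $B_S=0$ and $S$ is $K$-trivial.

\begin{defn}\label{defn: degeneration}
A \emph{strict Calabi--Yau variety} is a terminal projective $n$-fold with $K\sim0$, with simply connected smooth locus, and with $h^i(\Oo)=0$ for $0<i<n$. A \emph{degeneration} of such varieties is a projective morphism from $\mathcal X$ to a smooth pointed curve such that the general fibre is strict Calabi--Yau, the central fibre $X_0$ is reduced and reducible, $(\mathcal X,X_0)$ is dlt, and $K_{\mathcal X}\sim0$. Its strata are the lc centers of $(\mathcal X,X_0)$ and its sources are the minimal ones.
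\end{defn}

After a base change, every one-parameter family has a model of this kind or one with $K$-trivial central fibre \cite{Fuj11}. The strata satisfy $K_W+B_W\sim0$, so the sources are $K$-trivial.

We will use the following three results.

\begin{thm}[{\cite[Theorems 4.40 and 4.45]{Kol13}}]\label{thm: springs}
Let $(X,B)$ be dlt and let $X\to Z$ be a projective contraction with $K_X+B\sim_{\Qq,Z}0$. The strata that are minimal among those dominating $Z$ are birational to each other over $Z$. If $S$ is one of them, the algebraic closure of $\Cc(Z)$ in $\Cc(S)$ is Galois over $\Cc(Z)$, and every element of the Galois group is induced by a birational self-map of $S$.
\end{thm}

\begin{thm}[{\cite[Proposition 19, Theorem 49, Corollary 58]{KX16}}]\label{thm: KX}
Let $(X,B)$ be a dlt log Calabi--Yau pair.
\begin{enumerate}
\item Every stratum dominates the base of the maximal rationally connected (MRC) fibration of $X$.
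\item After replacing $(X,B)$ by a crepant birational $\Qq$-factorial dlt pair, there is a contraction $q:X\to Z$ such that every stratum dominates $Z$, and $\lf B\rf$ is the support of an effective divisor that is big and semi-ample on the generic fibre of $q$.
\end{enumerate}
\end{thm}

\begin{thm}[{\cite[Theorem 5.1]{AD13}}]\label{thm: AD}
Let $(V,\Delta)$ be a projective klt pair and let $V\to C$ be a contraction onto a smooth curve. Then $-(K_{V/C}+\Delta)$ is not nef and big.
\end{thm}

\subsection{Splittings}

By \cite[Theorem 1.5]{HP19}, every $K$-trivial variety $V$ has a quasi-\'etale cover $T=\prod T_i\to V$ in which each $T_i$ is indecomposable or abelian. We arrange that the abelian $T_i$ are isogenous to powers of pairwise non-isogenous simple abelian varieties. We call such a cover a \emph{splitting}, with \emph{components} $T_i$.

The tangent sheaf of $T$ is the direct sum of the pullbacks $\mathcal T_i$ of the tangent sheaves of the $T_i$. Quasi-\'etale covers of an indecomposable variety are indecomposable and have stable tangent sheaf \cite{GGK19}. By restricting to slices, we see that if $T_i$ is indecomposable, then $\mathcal T_i$ is stable for a product polarization and has no nonzero map to or from another $\mathcal T_j$.

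\begin{lem}\label{lem: canonical}
Let $V$ be $K$-trivial.
\begin{enumerate}
\item Up to order, the foliations $\mathcal T_i$ and the isogeny classes of the $T_i$ do not depend on the splitting. They are preserved by quasi-\'etale covers and by isomorphisms in codimension one.
\item If $V$ is terminal, it has a Galois splitting to which every birational self-map of $V$ lifts. The lifts permute the subfields $\Cc(T_i)\subset\Cc(T)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Every quasi-\'etale cover of a splitting $T$ is dominated by a product of quasi-\'etale covers of the $T_i$. So the endomorphism algebra of the tangent sheaf is the same on all quasi-\'etale covers of $T$. Its minimal central idempotents cut out the $\mathcal T_i$ with $T_i$ indecomposable, and the sum of the remaining ones. Now compare two splittings on a common cover, away from codimension two. These summands correspond, so their general leaves are isogenous. Finally, an isogeny of abelian varieties respects isotypic parts.

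(2) Birational self-maps of $V$ are isomorphisms in codimension one, so they act on $\pi=\pi_1(V_\reg)$ by outer automorphisms. A splitting gives a subgroup $\prod\pi_i\subset\pi$ of finite index. Since $\pi$ is finitely generated, this subgroup contains a characteristic subgroup $N$ of $\pi$ of finite index. The groups $N\cap\pi_i$ are normal in $N$. They are the images of the fundamental groups of the general leaves on the cover defined by $N$. By (1), they are permuted by deck transformations and by lifts of birational maps. So $\prod(N\cap\pi_i)$ defines the required splitting.
\end{proof}

Birational terminal $K$-trivial varieties are isomorphic in codimension one. So the factors of a $K$-trivial variety are birational invariants, up to isogeny.

\begin{lem}\label{lem: product}
Let $V$ be $K$-trivial, let $T$ be a splitting of a terminal model, and let $T'$ be the normalization of $V$ in $\Cc(T)$. Then $T'=\prod T_i'$ with $T_i'$ birational to $T_i$, and $\Pic(T')=\bigoplus\Pic(T_i')$. Every contraction from $T'$ to a projective variety is a product of contractions of the $T_i'$.
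\end{lem}

\begin{proof}
There are no nonzero homomorphisms between the Albanese varieties of different components. So every divisor class on $T$ is a sum of pullbacks from the $T_i$. The map $T\dashrightarrow T'$ is a birational contraction. Write the pullback of an ample divisor on $T'$ as $\sum D_i$ with $D_i$ coming from $T_i$. Then $T'$ is the product of the ample models of the $D_i$. The first sentence of the proof also gives the statement about $\Pic(T')$. Applying that statement to a semi-ample divisor gives the last assertion.
\end{proof}

\begin{lem}\label{lem: non-uniruled base}
Let $V$ be terminal and $K$-trivial, with a splitting $T$. Let $h:V\dashrightarrow Q$ be dominant, with $Q$ not uniruled. Then the components of the general fibres of $T\dashrightarrow Q$ are slices parallel to $A_0\times\prod_{i\in J}T_i$. Here $A_0$ is an abelian subvariety of the abelian part of $T$, and the $T_i$ with $i\in J$ are indecomposable.

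If $h$ is almost holomorphic, the factors of a component of its general fibre are the simple factors of $A_0$ and the $T_i$ with $i\in J$.
\end{lem}

\begin{proof}
We may take $Q$ smooth, so that $K_Q$ is pseudo-effective. Then the saturated subsheaf of $\bigoplus\mathcal T_i$ tangent to the fibres has non-negative slope. By polystability, it is a sum of some stable $\mathcal T_i$ and a constant subbundle of the abelian part. Its leaves are algebraic, which gives the first claim. If $h$ is almost holomorphic, a component of a general fibre is terminal and $K$-trivial, and the slice is a quasi-\'etale cover of it.
\end{proof}

The next lemma is close to an argument of Filipazzi and Xu \cite{FX26}.

\begin{lem}\label{lem: families}
Consider a projective family of $K$-trivial varieties over a base of finite type. The indecomposable components of splittings of its fibres are isogenous to members of a bounded family.
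\end{lem}

\begin{proof}
By Noetherian induction, we may shrink the base and replace it by a finite cover. So we can spread out a splitting of the geometric generic fibre. Let $\mathcal Y$ be the family obtained from an indecomposable component. We may assume that it has a simultaneous log resolution which is an isomorphism over the smooth loci of the fibres. By Lemma \ref{lem: canonical}, it suffices to show that every fibre $Y$ of $\mathcal Y$ has an indecomposable splitting.

Let $T\to Y$ be a splitting. The smooth loci of the fibres form a topological fibre bundle, so this cover extends to the family after a finite \'etale base change. Normalizing the resolution in it gives a locally trivial family of varieties with quotient singularities. Its special fibre $\widetilde T$ maps birationally to $T$, and its very general fibre is birational to an indecomposable variety. Since $h^1(\Oo)$ is constant, $T$ has no abelian component.

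Suppose that $T$ has more than one component. The projection $g:\widetilde T\to T_1$ satisfies $R^1g_*\Oo=0$, so it extends to nearby fibres \cite[Proposition 11.4]{KM92}. The targets are small deformations of $T_1$, so they are not uniruled. As in Lemma \ref{lem: non-uniruled base}, this contradicts the stability of the tangent sheaf of an indecomposable variety.
\end{proof}

\section{Admissible factors}

In this section we study finite quotients and Mori fibre spaces, and we construct the family $\mathcal B_c$. The first computation follows Koll\'ar and Larsen \cite{KL09}.

\begin{lem}\label{lem: abelian}
Let a finite group $G$ act on an abelian variety $A$, with $A/G$ uniruled. Then some simple factor of $A$ is as in Theorem \ref{thm: degenerations}(1) or (2).
\end{lem}

\begin{proof}
By the Reid--Tai criterion, some $g\in G$ fixes a point, which we take as the origin, and has eigenvalues $e^{2\pi ir_k}$ with $0\le r_k<1$ and $0<\sum r_k<1$. Let $d>1$ be the order of an eigenvalue. Let $A_d\subset A$ be the abelian subvariety on which the eigenvalues of $g$ have order $d$. If $d=2$, then $\dim A_d=1$.

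Assume that $d>2$. Since $H_1(A_d,\Qq)$ is a $\Qq(\zeta_d)$-vector space, at least one member of each conjugate pair of primitive $d$-th roots of unity is an eigenvalue. They cannot both be, because $\sum r_k<1$. So $A_d$ is isogenous to a power of an abelian variety with complex multiplication by $\Qq(\zeta_d)$, and
$$
\sum_{0<j<d/2,\ (j,d)=1}j<d .
$$
The left side is at least $\varphi(d)^2/8$, which leaves finitely many $d$. Checking them gives
$$
d\in\{3,4,5,6,7,8,9,10,12,14,15,18\}.
$$
For $d=3,4,6,8,12$, every CM type is induced from an imaginary quadratic field. For $d=5,7,9,10,14,18$, every proper CM subfield is imaginary quadratic. For $d=15$, the inequality $\sum r_k<1$ forces the type $\{1,2,4,7\}$, which is primitive.
\end{proof}

A \emph{plt Fano pair} will mean a plt log Calabi--Yau pair $(V,F)$ in which $F$ is an ample prime divisor that is $K$-trivial.

\begin{lem}\label{lem: Lefschetz}
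Let $(V,F)$ be a plt Fano pair with $\dim F\ge2$, and let $F^t\to F$ be a terminal model. Then every quasi-\'etale cover $\widehat F\to F^t$ has $h^1(\Oo_{\widehat F})=0$.
\end{lem}

\begin{proof}
Suppose not. Let $V_3\subset V$ be a general complete intersection threefold and put $F_2=F\cap V_3$. Since $F^t$ is smooth in codimension two, the preimage of $F_2$ is a smooth surface in $F^t_\reg$. Its preimage in $\widehat F$ is a connected \'etale cover on which the Albanese map of $\widehat F$ is not constant. The exceptional curves over $F_2$ form trees of rational curves. So this cover descends to an \'etale cover $F^+\to F_2$ with $h^1(\Oo_{F^+})>0$.

Let $U$ be a small neighbourhood of $F_2$ in $V_3$ that retracts onto $F_2$. The Lefschetz theorem \cite[II.1.2]{GM88} gives
$$
\pi_1(U_\reg)\simeq\pi_1((V_3)_\reg)\simeq\pi_1(V_\reg).
$$
So $F^+$ determines a quasi-\'etale cover $V^+\to V$. The preimage of $F_2$ in $V^+$ is normal, since the pair remains plt, and hence it is $F^+$. Now $V^+$ is a klt Fano variety, so $h^1(\Oo_{V^+})=0$. The surface $F^+$ is obtained from $V^+$ by cutting with ample divisors. Kawamata--Viehweg vanishing gives $h^1(\Oo_{F^+})=0$, a contradiction.
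\end{proof}

\begin{lem}\label{lem: bounded}
For every $c$ there is a bounded family $\mathcal B_c$ with the following property. Let $S$ be $K$-trivial of dimension at most $c$. Assume that either
\begin{enumerate}
\item[(a)] $S/G$ is rationally connected for some finite group $G\subset\Bir(S)$, or
\item[(b)] there are a contraction $S\to Z$ with $Z$ rationally connected and an integral $\Qq$-Cartier divisor $N$ on $S$, such that the general fibre $F$ belongs to a plt Fano pair $(V,F)$ with $N|_F\sim_\Qq F|_F$.
\end{enumerate}
Then every indecomposable factor of $S$ is isogenous to a member of $\mathcal B_c$.
\end{lem}

\begin{proof}
Consider plt log Calabi--Yau pairs of dimension at most $c+1$ whose coefficients are $1$ or of the form $1-1/k$. Their positive log discrepancies are bounded below by some $\epsilon(c)>0$. Otherwise, extracting divisors of smaller and smaller log discrepancy would contradict the global ACC \cite[Theorem 1.5]{HMX14}.

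(a) Take $T$ as in Lemma \ref{lem: canonical}(2) and let $\Gamma$ be the group of lifts of $G$. For $H$ ample on $T$, the ample model $T^e$ of $\sum_{g\in\Gamma}g^*H$ is isomorphic to $T$ in codimension one, and $\Gamma$ acts regularly on it. The crepant quotient $(V,\Delta)$ is a rationally connected $\epsilon$-lc log Calabi--Yau pair with coefficients at least $1/2$.

By \cite[Theorem 1.6 and Corollary 1.8]{Bir23}, such $V$ are bounded up to isomorphism in codimension one, and the index of $K_V+\Delta$ is bounded. Since $\Delta\equiv-K_V$, the divisor $\Delta$ is bounded as well. So the index one cover $\widehat V$ is bounded in codimension one. It is $K$-trivial with $K_{\widehat V}\sim0$. It is the quotient of $T^e$ by the subgroup that preserves the volume form, so $T^e\to\widehat V$ is quasi-\'etale. Lemmas \ref{lem: canonical} and \ref{lem: families} now apply.

(b) The variety $V$ is an $\epsilon$-lc Fano variety. So the volume of $N|_F$, which is $(-K_V)^{\dim V}$, is bounded \cite{Bir21}. If $Z$ is a point, $S=F$ is bounded. Otherwise, the generalized pair given on $Z$ by the canonical bundle formula is $\delta$-lc for some $\delta(c)>0$, by \cite[Theorem 1.9]{Bir23}. By \cite[Theorem 1.7]{Bir23}, $Z$ is then isomorphic in codimension one to a variety $\overline Z$ with a very ample divisor $H$ of bounded degree.

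Take a resolution of $S$ that maps to $\overline Z$. Its canonical class is represented by an effective divisor that is very exceptional over $\overline Z$. An MMP over $\overline Z$ contracts this divisor \cite[Theorem 1.8]{Bir12}. Passing to the relative ample model of $N$, we get a $K$-trivial model $f:\overline S\to\overline Z$ with general fibre $F$.

We now use Jiao's theorem \cite{Jia22}. It gives birational boundedness for klt pairs of fixed dimension and coefficients whose log canonical class is semi-ample of fixed Iitaka volume, provided that an integral divisor is ample of bounded volume on the general fibre. Apply it to $(\overline S,\frac12f^*H')$ with $H'\in|2H|$ general. It shows that $S$ is birationally bounded.

Finally, a smooth projective family has a relative good minimal model as soon as one fibre has a good minimal model \cite[Theorem 1.2]{HMX18}. So suitable terminal models of our varieties $S$ lie in finitely many families of $K$-trivial varieties, and Lemma \ref{lem: families} applies.
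\end{proof}

From now on $c$ and $\mathcal B_c$ are fixed.

\begin{defn}\label{defn: Sigma}
A factor is \emph{admissible} if it is as in Theorem \ref{thm: degenerations}. Let $S$ be $K$-trivial of dimension at most $c$, and let $T$ be a splitting of a terminal model as in Lemma \ref{lem: canonical}(2). We write
$$
T=P\times\Sigma,
$$
where $\Sigma$ is the product of the components whose factors are not admissible. The images in $S$ of the general slices $\{p\}\times\Sigma$ are the \emph{$\Sigma$-leaves} of $S$.
\end{defn}

By Lemma \ref{lem: canonical}, birational maps between $K$-trivial varieties preserve $\Sigma$-leaves. Lifts to $T$ of birational self-maps of $S$ preserve $\Cc(P)$ and $\Cc(\Sigma)$.

\begin{lem}\label{lem: quotients}
For every finite group $\Gamma\subset\Bir(\Sigma)$, the quotient $\Sigma/\Gamma$ is not uniruled.
\end{lem}

\begin{proof}
First, all factors of a variety as in Lemma \ref{lem: bounded}(a) are admissible. Indeed, the lifts of $G$ act on the product of the non-admissible abelian components, and the quotient is rationally connected. By Lemma \ref{lem: abelian}, this product is a point.

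As in the proof of Lemma \ref{lem: bounded}, choose a terminal model $\Sigma^e$ on which $\Gamma$ acts regularly. Suppose that $\Sigma^e/\Gamma$ is uniruled. Its MRC fibration is almost holomorphic, with a non-uniruled base and rationally connected fibres of positive dimension. Let $R\subset\Sigma^e$ be a component of the preimage of a general fibre. Then $R$ satisfies Lemma \ref{lem: bounded}(a), so its factors are admissible. But they are factors of $\Sigma$ by Lemma \ref{lem: non-uniruled base}, a contradiction.
\end{proof}

\begin{lem}\label{lem: Mori fibre}
Let $(W,S+\Delta)$ be a $\Qq$-factorial plt log Calabi--Yau pair with $\lf\Delta\rf=0$, where $S$ is prime, not uniruled, and of dimension at most $c$. Let $f:W\to Z$ be a Mori fibre space such that $S$ is $f$-ample. Then $f$ is generically finite on the $\Sigma$-leaves of $S$.
\end{lem}

\begin{proof}
This is clear if the fibres of $f$ are curves. Otherwise, let $V$ be a general fibre and put $F=S\cap V$. The different on $S$ is zero. So $\Delta$ is disjoint from $S$, and $N=S|_S$ is integral. Since $F$ is ample and $\dim V\ge2$, it follows that $\Delta|_V=0$ and that $(V,F)$ is a plt Fano pair.

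Suppose that the lemma fails. By Lemma \ref{lem: product}, there is a component $T_i$ of $\Sigma$ whose general slices do not map generically finitely to $Z$.

If $T_i$ is abelian, then an abelian subvariety of $T_i$ is contracted. It has dimension at least two, because elliptic curves are admissible. So $\dim F\ge2$, and a quasi-\'etale cover of a terminal model of $F$ has a non-constant map to $T_i$. This contradicts Lemma \ref{lem: Lefschetz}.

Assume that $T_i$ is indecomposable. Let $Z\dashrightarrow Q$ be the MRC fibration, let $Z_t$ be a general fibre, and let $S_t\subset S$ be its preimage. The slices parallel to $T_i$ do not map generically finitely to $Q$. By Lemma \ref{lem: non-uniruled base}, they are contracted to points and $T_i$ is a factor of $S_t$. But $S_t\to Z_t$ satisfies Lemma \ref{lem: bounded}(b). So $T_i$ is admissible, again a contradiction.
\end{proof}

\section{A minimum principle for sources}

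The next theorem is what makes our bounds independent of the dimension. It compares each source only with the strata of one more dimension.

\begin{thm}\label{thm: minimum principle}
Let $(X,B)$ be a $\Qq$-factorial dlt log Calabi--Yau pair whose sources are not uniruled and have dimension at most $c$. Let $q:X\to Z$ be a contraction such that every stratum dominates $Z$. Assume that $q$ is not generically finite on the $\Sigma$-leaves of a source. Then some source is covered by a family of curves $\gamma$ that are contracted by $q$ and satisfy
$$
E\cdot\gamma\le0\quad\text{for every component $E$ of $\lf B\rf$.}
$$
\end{thm}

\begin{proof}
For a source $S$, let $L_S$ be a component of a general fibre of $q$ on a $\Sigma$-leaf. Birational maps of sources over $Z$ preserve these subvarieties. By Theorem \ref{thm: springs}, the number $e=\dim L_S>0$ does not depend on $S$.

Fix a very ample divisor $A$ on $X$, and choose $S$ so that $A^e\cdot L_S$ is minimal. Put $L=L_S$ and let $\gamma$ be the intersection of $L$ with $e-1$ general members of $|A|$.

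Suppose that $E\cdot\gamma>0$. Then $E$ meets $S$, so it contains $S$. Let $W$ be the stratum of dimension $\dim S+1$ that contains $S$ and is not contained in $E$. The components of $\lf B_W\rf$ are sources. They are disjoint, so $(W,B_W)$ is plt. Near $S$ we have $E|_W=S$. Thus $S$ is $\Qq$-Cartier on $W$ and $S\cdot\gamma>0$.

\medskip
\noindent\textit{Step 1: an MMP on $W$.} For small rational $\delta>0$, the divisor $\delta A-S$ is not pseudo-effective over $Z$. It is $\Qq$-linearly equivalent to $K_W+\Theta$ with $(W,\Theta)$ klt and $\Theta$ big. Pass to a small $\Qq$-factorialization and run a $(K_W+\Theta)$-MMP over $Z$ with scaling of $A$. By \cite{BCHM10}, it ends with a Mori fibre space $f:W'\to Z'$. We mark birational transforms on $W'$ by a prime.

The divisor $S$ is positive on every extremal ray of this MMP, so it is not contracted. As long as the pair is plt, the other components of $\lf B_W\rf$ are disjoint from $S$, so they are not contracted either. By induction, the pair remains plt throughout.

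The last scaling constant gives a rational number $\ell>0$ such that $A'-\ell S'\sim_\Qq f^*H$ with $H$ nef over $Z$. Every step is $(A-\ell S)$-non-positive. On a common resolution $p:V\to W$, $p':V\to W'$, the negativity lemma gives
\begin{equation}\label{eq: negativity}
p'^*(A'-\ell S')\le p^*(A-\ell S),\qquad p^*A\le p'^*A' .
\end{equation}
Both differences are $p'$-exceptional, so they do not contain the transform of $L$.

Let $\xi$, $\eta$, $N$, $N'$ be the pullbacks of $A$, $f^*H$, $S$, $S'$ to a resolution of this transform. Then $\xi$ and $\eta$ are nef, and
\begin{equation}\label{eq: effective}
\xi-\ell N-\eta\quad\text{and}\quad\eta+\ell N'-\xi\quad\text{are effective.}
\end{equation}
Since $N\cdot\xi^{e-1}>0$, we get $\eta\cdot\xi^{e-1}<\xi^e$. The Khovanskii--Teissier inequality then gives
\begin{equation}\label{eq: drop}
\eta^e<\xi^e=A^e\cdot L .
\end{equation}

\medskip
\noindent\textit{Step 2: $W$ contains no other source.} Suppose that $S_2\subset W$ is a second source. Then $S_2'$ is disjoint from the $f$-ample divisor $S'$. So $S_2'$ contains no fibre of $f$, and it is $f$-ample as well. Hence the general fibre of $f$ is $\Pp^1$, and both $S'$ and $S_2'$ map birationally to $Z'$.

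The resulting map $S\dashrightarrow S_2$ is birational over $Z$, so it takes $L$ to some $L_{S_2}$. On $S_2'$ we have $A'\sim_\Qq f^*H$. The second inequality in \eqref{eq: negativity} therefore gives
$$
A^e\cdot L_{S_2}\le H^e\cdot f(L)=\eta^e<A^e\cdot L .
$$
This contradicts the choice of $S$.

\medskip
\noindent\textit{Step 3: positivity on the Mori fibre space.} We now have $B_{W'}=S'+\Delta'$ with $\lf\Delta'\rf=0$. By Lemma \ref{lem: Mori fibre}, $f$ is generically finite on $\Sigma$-leaves. Add a small ample $\Qq$-divisor to $H$ to obtain $H_1$, ample over $Z$, and let $\eta_1$ be its pullback to the resolution of $L$. By \eqref{eq: drop}, we may assume that $0<\eta_1^e<\xi^e$. Then
$$
\xi\cdot\eta_1^{e-1}\ge(\xi^e)^{1/e}(\eta_1^e)^{1-1/e}>\eta_1^e\ge\eta\cdot\eta_1^{e-1}.
$$
Together with \eqref{eq: effective}, this gives
\begin{equation}\label{eq: positive}
N'\cdot\eta_1^{e-1}>0 .
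\end{equation}

\medskip
\noindent\textit{Step 4: the image of $L$ is not uniruled.} The morphism $S'\to Z'$ is either a contraction or generically of degree two. Let $G\subset\Bir(S)$ be trivial in the first case and generated by the covering involution in the second. Let $\Gamma$ be the finite group of lifts of $G$ to $T=P\times\Sigma$.

By Lemma \ref{lem: product}, the normalization of $S'$ in $\Cc(T)$ is a product $P'\times\Sigma'$. Its map to $Z'$ has Stein factorization
$$
P'\times\Sigma'\to Z_P\times Z_\Sigma\to Z' .
$$
By Step 3, $Z_\Sigma$ is birational to $\Sigma$. The group $\Gamma$ acts diagonally on $Z_P\times Z_\Sigma$, with quotient $Z'$. So the general fibre of $Z'\to Z_P/\Gamma$ is a quotient of $Z_\Sigma$ by a finite group. It is not uniruled by Lemma \ref{lem: quotients}.

The variety $M=f(L)$ is a connected component of a general fibre of the map from $Z'$ to its image in $(Z_P/\Gamma)\times Z$. Hence $M$ is normal and not uniruled.

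\medskip
\noindent\textit{Step 5: restriction to a curve.} Let $C\subset M$ be a general complete intersection curve for a large multiple of $H_1$. Since $M$ is not uniruled, $K_M\cdot C\ge0$. Let $(W_C,S_C+\Delta_C)$ be the restriction of $(W',S'+\Delta')$ over $C$. It is plt, and adjunction gives
\begin{equation}\label{eq: adjunction}
-(K_{W_C/C}+\Delta_C)\equiv S_C+f^*(K_M|_C).
\end{equation}

Each component of the preimage of $S_C$ in $P'\times\Sigma'$ has the form $F\times C'$. Here $F$ is a general fibre of $P'\to Z_P$. The curve $C'$ is cut out by pullbacks of multiples of $H_1$ on a subvariety that covers a general $L$.

By Lemma \ref{lem: product}, the pullback of the divisor $S'$ to $F\times C'$ is a sum of pullbacks from $F$ and from $C'$. The first summand is ample because $S'$ is $f$-ample. The second has positive degree by \eqref{eq: positive}. So the effective divisor $S_C$ is ample on its own support, and is therefore nef and big. Then \eqref{eq: adjunction} contradicts Theorem \ref{thm: AD}.
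\end{proof}

\begin{lem}\label{lem: descent}
In the setting of Theorem \ref{thm: springs}, assume that $S$ is birational to a $K$-trivial variety of dimension at most $c$, and that $\Cc(\Sigma)$ is algebraic over $\Cc(Z)$. Then $\Cc(\Sigma)^\Gamma\subset\Cc(Z)$ for some finite group $\Gamma\subset\Bir(\Sigma)$.
\end{lem}

\begin{proof}
Let $K$ be the algebraic closure of $\Cc(Z)$ in $\Cc(T)$. Consider all lifts to $T$ of birational self-maps of $S$ over $Z$. They act on $K$ through a finite group. Since $T$ is Galois over $S$, Theorem \ref{thm: springs} shows that the fixed field is $\Cc(Z)$. This group preserves $\Cc(\Sigma)\subset K$, and we let $\Gamma$ be its image in $\Bir(\Sigma)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: pairs}]
We must show that $\Sigma$ is a point. Take $q:X\to Z$ as in Theorem \ref{thm: KX}(2). Let $D$ be the effective divisor with support $\lf B\rf$ that is big and semi-ample on the generic fibre.

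Suppose that $q$ is not generically finite on $\Sigma$-leaves, and let $S$ and $\gamma$ be given by Theorem \ref{thm: minimum principle}. A general $\gamma$ lies in a general fibre of $q$, so $D\cdot\gamma\ge0$. All coefficients of $D$ are positive. Hence $E\cdot\gamma=0$ for every component $E$ of $\lf B\rf$, and $D\cdot\gamma=0$. Since $D$ is big over $Z$, there is an effective $\Qq$-divisor $G_0$ with $G_0\cdot\gamma<0$.

Choose a chain of strata $X=W_0\supset W_1\supset\dots\supset W_k=S$, each a divisor in the previous one. Then $W_i$ is a connected component of $E|_{W_{i-1}}$ for some $E$. So it is $\Qq$-Cartier on $W_{i-1}$ and has degree zero on $\gamma$. Define
$$
G_i=\bigl(G_{i-1}-(\operatorname{mult}_{W_i}G_{i-1})W_i\bigr)\big|_{W_i}.
$$
Then $G_k$ is effective on $S$ and $G_k\cdot\gamma=G_0\cdot\gamma<0$. This is impossible, because the curves $\gamma$ cover $S$.

So $q$ is generically finite on $\Sigma$-leaves. By Lemma \ref{lem: product}, $\Cc(\Sigma)$ is algebraic over $\Cc(Z)$. By Lemma \ref{lem: descent}, the rationally connected variety $Z$ dominates $\Sigma/\Gamma$ for some finite group $\Gamma$. This quotient is not uniruled by Lemma \ref{lem: quotients}, so it is a point.
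\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: degenerations}]
Let $n$ be the dimension of the fibres. Suppose that $r=\dim\Sigma>0$. Since $X_0$ is reducible, $r<n$. We will show that $H^r(X_0,\Oo_{X_0})\ne0$.

Call a tensor on a variety \emph{regular} if it is holomorphic on a smooth projective model. Fix a sufficiently divisible $m$. The $m$-th power of the volume form of $\Sigma$ defines a regular section $\sigma_S$ of $(\Omega^r)^{\otimes m}$ on each source $S$. By Lemma \ref{lem: canonical}, birational maps between sources preserve these sections up to scalars.

\medskip
\noindent\textit{Step 1: extension to all strata.} Let $W$ be a stratum, with MRC fibration $W\dashrightarrow Q$, and let $S\subset W$ be a source. The general fibre of $W\dashrightarrow Q$ is a rationally connected dlt log Calabi--Yau pair. By Theorem \ref{thm: KX}(1), the components of the general fibre of $S\dashrightarrow Q$ are sources of this pair. Their factors are admissible by Theorem \ref{thm: pairs}. So $\Cc(\Sigma)$ is algebraic over $\Cc(Q)$ by Lemma \ref{lem: non-uniruled base}.

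Apply Lemma \ref{lem: descent} over an open subset of $Q$. It gives a dominant map $Q\dashrightarrow\Sigma/\Gamma$. By Lemma \ref{lem: quotients}, the quotient of an equivariant terminal model of $\Sigma$ is not uniruled. So it has no branch divisor and has canonical singularities. The $m$-th power of the volume form is therefore regular on it. Let $\sigma_W$ be its pullback to $W$.

The tensor $\sigma_W$ is regular and restricts to $\sigma_S$ on $S$. All sources in $W$ are birational over $Q$. So $\sigma_W$ restricts to a nonzero multiple of $\sigma_{S_2}$ on every source $S_2\subset W$.

A regular tensor on a stratum is pulled back from the base of its MRC fibration, and a source dominates this base. So such a tensor is determined by its restriction to a source. It follows that, for all strata $W_2\subset W$,
\begin{equation}\label{eq: compatible}
\sigma_W|_{W_2}\ \text{is a nonzero multiple of}\ \sigma_{W_2}.
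\end{equation}

\medskip
\noindent\textit{Step 2: roots.} We claim that $\sigma_W$ does not vanish along any prime divisor over $W$ whose log discrepancy for $(W,B_W)$ is at most one. Such a divisor appears on a $\Qq$-factorial crepant model with effective boundary. The tangent sheaf of a $\Qq$-factorial lc pair with nef anti-log canonical class is generically nef \cite[Theorem 1.4]{Ou23}. If $\sigma_W$ vanished along a divisor there, the saturated conormal sheaf of the fibres of the map to $\Sigma/\Gamma$ would have positive degree. This proves the claim.

In particular, the lines spanned by the local $m$-th roots of $\sigma_W$ form a local system $\mathbb L_W\subset\Omega^r$ on $W_\reg$.

Cut $\mathcal X$ by $n-2$ general very ample divisors. This gives a normal threefold fibred in surfaces $Y_t$. Let $E$ be a component of $X_0$. The surface $E\cap Y_0$ is klt. By the claim, $\mathbb L_E$ extends over its minimal resolution. The exceptional curves form trees of rational curves, so $\mathbb L_E$ extends over $E\cap Y_0$ itself.

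Let $W$ be a component of $E\cap E'$. By \eqref{eq: compatible}, restriction of forms identifies both $\mathbb L_E$ and $\mathbb L_{E'}$ with $\mathbb L_W$ on a dense open subset of the smooth curve $W\cap Y_0$. These identifications extend to the whole curve. They satisfy the cocycle condition at the triple points, where $X_0$ has simple normal crossings. We obtain a local system $\mathbb L$ on $Y_0$.

\medskip
\noindent\textit{Step 3: gluing.} For general $t$, the surface $Y_t$ lies in the smooth locus of the fibre. So it is simply connected by the Lefschetz theorem. The threefold is normal and $Y_0$ is reduced, so $\pi_1(Y_t)\to\pi_1(Y_0)$ is surjective. Hence $\mathbb L$ has a nonzero global section.

By the Lefschetz theorem again, this section extends to a section $\omega_E$ of $\mathbb L_E$ on each $E_\reg$. The $\omega_E$ are nonzero regular $r$-forms. On each component of $E\cap E'$, the restrictions of $\omega_E$ and $\omega_{E'}$ are sections of the same local system that agree along $Y_0$. So they are equal.

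Take a log resolution of $(\mathcal X,X_0)$ that is an isomorphism over the simple normal crossing locus, and let $\widetilde X_0=\bigcup\widetilde E$ be the birational transform of $X_0$. The Mayer--Vietoris spectral sequence of $\widetilde X_0$ degenerates at $E_2$. So the classes $[\overline{\omega_E}]$ are restrictions of a single class in $H^r(\widetilde X_0,\Cc)$. Its image in $H^r(\widetilde X_0,\Oo)$ is nonzero, as we see by restricting to $\widetilde E$.

Dlt pairs are rational \cite[Section 2.5]{Kol13}, so $H^r(X_0,\Oo)=H^r(\widetilde X_0,\Oo)\ne0$. On the other hand, $X_0$ is Du Bois, so $h^r(\Oo)$ is constant in the family \cite{KK10}. It vanishes on the general fibre because $0<r<n$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: consequences}]
Each of the four fields has degree at most eight and has finitely many CM types. This gives (1).

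In (2), the terminal model is itself a product of indecomposable varieties $Y$ with simply connected smooth loci. Each $Y$ is isomorphic in codimension one to the universal quasi-\'etale cover of a member of $\mathcal B_c$. The smooth loci of the members of $\mathcal B_c$ have finitely many topological types. So these covers have bounded degree, and they form a bounded family.
\end{proof}

\end{document}
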